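\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The Sharp Favard Length Bound]{The Sharp Favard Length Bound for Self-Similar Sets in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cS\subset\R^d$ be a self-similar set generated by $L$ homotheties of ratio $1/L$. Assume that the open set condition holds and that $\cS$ does not lie on a line. We prove that the $L^{-N}$-neighbourhood of $\cS$ has Favard length $O(N^{-1}\log N)$. This covers every purely unrectifiable rational product Cantor set of dimension one, with no condition on the cyclotomic divisors of its digit sets. For the four-corner Cantor set it improves Marshall's bound $N^{-1/5+u}$ and matches the lower bound of Bateman and Volberg, so the exact order of decay is $N^{-1}\log N$.
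\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and write $\pi_\theta(x):=\theta\cdot x$. The \emph{Favard length} of a set $F\subset\R^d$ is
\[
\Fav(F):=\int_{\mathbb S^{d-1}}|\pi_\theta(F)|\,d\sigma^{d-1}(\theta),
\]
where $\sigma^{d-1}$ is normalized surface measure. Suppose that $F$ is compact, purely $1$-unrectifiable and of finite length. By the Besicovitch--Federer theorem \cite[Chapter 18]{MattilaBook}, the Favard length of its $\delta$-neighbourhood $\cN_\delta(F)$ tends to zero with $\delta$. The Favard length problem, posed by Peres and Solomyak \cite{PS}, is to find the rate. We describe our answer for the standard example first, and then give the general theorem.

\subsection{The four-corner Cantor set}
Let $\mathcal K$ be the set of sums $\sum_{k\ge1}4^{-k}a_k$ with $a_k\in\{0,3\}^2$.

\begin{theorem}\label{thm:corner}
There is a constant $C$ such that, for every $N\ge2$,
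\[
C^{-1}\frac{\log N}{N}\le\Fav\big(\cN_{4^{-N}}(\mathcal K)\big)\le C\frac{\log N}{N}.
\]
\end{theorem}

The lower bound is due to Bateman and Volberg \cite{BV}, who gained a logarithm over Mattila's general bound $N^{-1}$ \cite{Mattila}. We prove the upper bound. The first explicit upper bound appeared in \cite{PS}. Nazarov, Peres and Volberg \cite{NPV} obtained $N^{-1/6+u}$ for every $u>0$, and Marshall \cite{Mar} improved this to $N^{-1/5+u}$.

\subsection{General self-similar sets}
Let $\cA\subset\R^d$ have $L$ elements, put $S_a(x):=(x+a)/L$ for $a\in\cA$, and let $\cS$ be the attractor of these maps. The \emph{open set condition} asks for a nonempty bounded open set $U$ whose images $S_aU$ are disjoint subsets of $U$.

\begin{theorem}\label{thm:main}
Suppose that the open set condition holds and that $\cA$ is not contained in a line. Then, for every $N\ge2$,
\[
\Fav\big(\cN_{L^{-N}}(\cS)\big)\le C_{\cA}\frac{\log N}{N}.
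\]
\end{theorem}

Earlier power laws depended on the arithmetic of $\cA$. They were proved for the Sierpi\'nski gasket in \cite{BoV1}, and for classes of planar product sets in \cite{LZ,BLV,LM}. The main theorem of \cite{Mar} treats rational product Cantor sets in every dimension. It assumes a cardinality or cyclotomic condition on each digit set, and gives $N^{-\epsilon}$ or $N^{-\epsilon/\log\log N}$. For general separated planar sets of the above form, the best bound was $e^{-c\sqrt{\log N}}$ \cite{BoV2}.

The rate $N^{-1}$ is known for several random constructions \cite{PS,CSS,CDD}. Jia, Mangiapanello, Marshall and Risner \cite{JMMR} recently constructed, for each $\alpha<1$, a deterministic self-similar set with the bound $N^{-\alpha}$. Their maps involve irrational rotations.

\subsection{Outline of the paper}
We study the increments $E_k(\theta)$ of the $L^2$ energy of the projected measure from one generation to the next. Section \ref{sec:setup} defines them. Section \ref{sec:conv} shows that they converge exponentially fast in $L^1(d\theta)$ to a limit $E(\theta)$. Put $D:=\sum_k|E_k-E|$. In Section \ref{sec:comb} a stopping-time argument bounds the projection of generation $N$ by
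\[
C\Big(\frac{\log N}{N}+\frac{D(\theta)}{NE(\theta)}\Big)
\]
for most $\theta$. It then remains to show that $\{E\le\delta D\}$ has measure $O(\delta)$. If $E(\theta)$ is small, the projected cylinders nearly tile (Section \ref{sec:tiling}). A small change of direction compresses such a tiling and creates overlap (Section \ref{sec:rigid}). Section \ref{sec:end} completes the proof.

Several ingredients have earlier sources. Stopping at the first high stack, and iterating by self-similarity with the maximal inequality, comes from \cite{NPV} and its refinement in \cite{Mar}. Sorting pairs by their common prefix is used in \cite{BV}. The lower bound there comes from the slow growth of overlap near one tiling direction, and Section \ref{sec:rigid} may be viewed as a converse. Exact tiling directions were studied by Kenyon \cite{Ken}.

\section*{Notation and Standing Assumptions}
\begin{itemize}
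\item We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $\cA$ and on fixed auxiliary exponents. We write $X\approx Y$ if also $Y\lesssim X$. Lebesgue measure is denoted by $|\cdot|$.
\item The hypotheses of Theorem \ref{thm:main} are in force, so $L\ge3$. After a translation and a dilation, $0\in\cA\subset B:=\overline B(0,1/100)$. Then $S_aB\subset B$ and $\cS\subset B$.
\item We assume that $\cA$ spans $\R^d$. Passing to the span does not decrease the Favard length of the neighbourhoods, since contracting a subset of $\R$ does not lengthen its $\delta$-neighbourhood.
\item Directions range over the annulus $\Theta:=\{1\le|\theta|\le2\}\subset\R^d$, with Lebesgue measure.
\item We put $\phi_r:=r^{-1}\one_{[-r/2,r/2]}$ and $\Phi_k:=\phi_{L^{-k}}*\phi_{L^{-k}}$, so that $\Phi_k(u)=L^k(1-L^k|u|)_+$.
\end{itemize}

\section{Cylinders and Projection Energies}\label{sec:setup}

\subsection{The symbolic tree}
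Let $\mu$ be the self-similar probability measure on $\cS$ with equal weights. For a word $w\in\cA^k$, put $S_w:=S_{w_1}\circ\dots\circ S_{w_k}$ and
\[
z_w:=S_w(0)\in\cS,\qquad \cS_w:=S_w\cS,\qquad \mu_w:=L^{-k}(S_w)_\#\mu.
\]
Let $\cS^N:=\bigcup_{w\in\cA^N}S_wB$. Boundedly many translates of $\cS^N$ cover $\cN_{L^{-N}}(\cS)$, so it suffices to estimate $\int_\Theta|\pi_\theta\cS^N|\,d\theta$.

\begin{lemma}\label{lem:geom}
There are $c_0,c_1>0$ such that the following hold for $0<r\le1$.
\begin{enumerate}[(a)]
\item $\mu(B(x,r))\approx r$ for all $x\in\cS$.
\item If $a\ne b$, the points within distance $r$ of $\cS_b$ have $\mu_a$-measure $\lesssim r^{c_0}$.
\item $\cS$ can be partitioned into cells of diameter at most $r$ and mutual distance at least $c_1r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Hutchinson's theorem \cite{Hut}.

(b) By Schief's theorem \cite{Schief}, the open set $U$ can be chosen to meet $\cS$. So there is a word $v$ with $\cS_v\subset U$. If $w$ begins with $a$, then $\cS_{wv}$ has distance $\gtrsim L^{-|w|}$ from the complement of $S_aU$, and hence from $\cS_b\subset\overline{S_bU}$. The proportion of words of length $k$ in which $v$ does not occur is exponentially small in $k$. This proves (b).

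(c) The set $\cS$ is totally disconnected. Otherwise, having finite length, it would contain a rectifiable arc. At almost every point of this arc $\cS$ would have an approximate tangent, which by (a) would be a true tangent. This is impossible, since every point lies in arbitrarily small copies of the noncollinear set $\cS$.

If (c) failed, there would be chains in $\cS$ whose steps are arbitrarily small compared with their diameter. Rescale each chain by a power of $L$ to have diameter $\approx1$. By (a), it then lies in boundedly many translates of $\cS$. A Hausdorff limit gives a nondegenerate continuum inside finitely many translates of $\cS$. But a finite union of totally disconnected compact sets is totally disconnected.
\end{proof}

\subsection{Energy increments}
Sort pairs of points by the length $i$ of their common prefix:
\[
\mu\times\mu=\sum_{i\ge0}\lambda_i,\qquad \lambda_i:=\sum_{w\in\cA^i}\sum_{a\ne b}\mu_{wa}\times\mu_{wb}.
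\]
Let $\nu_\theta:=(\pi_\theta)_\#\mu$, and define
\[
g_k^\theta(s):=\iint\Phi_k\big(s+\pi_\theta(x-x')\big)\,d\mu\,d\mu,\qquad
M_k(\theta):=g_k^\theta(0)=\|\nu_\theta*\phi_{L^{-k}}\|_2^2 .
\]
The function $g_k^\theta$ is a probability density and an autocorrelation, so $g_k^\theta\le M_k$. For $k\ge1$ it is supported in $[-\frac12,\frac12]$. For $u,v\in\cA^j$ put $s_{uv}:=L^j\pi_\theta(z_u-z_v)$. By scaling,
\begin{equation}\label{eq:scale}
\iint\Phi_{j+\ell}(\pi_\theta(x-x'))\,d\mu_u\,d\mu_v=L^{-j}g_\ell^\theta(s_{uv}).
\end{equation}

Set $E_0:=M_0\in[\frac12,1]$, and for $k\ge1$ set
\[
E_k(\theta):=\int\Phi_k(\pi_\theta(x-x'))\,d\lambda_0 .
\]
Scaling also shows that
\begin{equation}\label{eq:incr}
\int\Phi_k(\pi_\theta(x-x'))\,d\lambda_i=E_{k-i}\quad(i<k),\qquad M_k=E_0+\dots+E_k .
\end{equation}
We have $M_k\le L^k$, and $M_j\le L^{j-\ell}M_\ell$ for $j\ge\ell$. Comparing supports of the kernels gives
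\begin{equation}\label{eq:stable}
E_{k+1}(\theta')\lesssim E_k(\theta)\quad\text{and}\quad g_{k+1}^{\theta'}\lesssim g_k^\theta\qquad\text{if }|\theta-\theta'|\le L^{-k}.
\end{equation}
Finally, $\int_\Theta\Phi_k(\pi_\theta z)\,d\theta\lesssim|z|^{-1}$, and $\lambda_0\{|x-x'|\le r\}\lesssim r^{1+c_0}$ by Lemma \ref{lem:geom}. Hence
\begin{equation}\label{eq:short}
\int_\Theta\int_{|x-x'|\le r}\Phi_k(\pi_\theta(x-x'))\,d\lambda_0\,d\theta\lesssim r^{c_0},\qquad \int_\Theta E_k\lesssim1 .
\end{equation}

\section{Convergence of the Energy Increments}\label{sec:conv}

In this section $\gamma>0$ denotes a constant depending only on $\cA$, which may decrease from one statement to the next.

\subsection{A Fourier estimate}
The first lemma is of Erd\H os--Kahane type; compare \cite{Tsujii,MS}.

\begin{lemma}\label{lem:fourier}
\begin{enumerate}[(a)]
\item For each $\eps>0$ there is $\vartheta\in(0,1)$ such that $\|g_\ell^\theta\|_2^2\lesssim M_\ell(\theta)^{1-\vartheta}L^{\eps\vartheta\ell}$ for all $\ell$ and $\theta$.
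\item $\int_\Theta\|g_{\ell+1}^\theta-g_\ell^\theta\|_2^2\,d\theta\lesssim L^{-\gamma\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q(s):=(L-2+2|\cos\pi s|)/L$ and $\Pi(s):=\prod_{i\ge1}q(L^{-i}s)$. The product formula for $\widehat\mu$ gives $|\widehat\mu(\zeta)|\le\Pi(a\cdot\zeta)$ for every nonzero $a\in\cA$. By periodicity and induction,
\[
\int_0^{L^k}\prod_{i=1}^kq(L^{-i}s)^p\,ds\le\Big(\sup_s\sum_{j=0}^{L-1}q\big((s+j)/L\big)^p\Big)^k .
\]
The supremum tends to $1$ as $p\to\infty$. So for some $p=p(\eps)>4$ we have $\int_{-R}^R\Pi^p\lesssim R^\eps$ for all $R\ge1$.

(a) Since $\max_a|a\cdot\theta|\approx1$, it follows that $\int|\widehat\mu(\xi\theta)|^p\widehat\Phi_\ell(\xi)\,d\xi\lesssim L^{\eps\ell}$. The same integral with exponent $2$ equals $M_\ell$. With exponent $4$ it dominates $\|g_\ell^\theta\|_2^2$. Apply H\"older's inequality with $\vartheta=2/(p-2)$.

(b) Take $\eps=1/4$ and use two linearly independent digits. This gives $\int_{|\zeta|\le R}|\widehat\mu|^{2p}\lesssim R^{d-3/2}$. Lemma \ref{lem:geom}(a) gives $\int_{|\zeta|\le R}|\widehat\mu|^2\lesssim R^{d-1}$. By H\"older's inequality, $\int_{|\zeta|\le R}|\widehat\mu|^4\lesssim R^{d-1-\gamma}$ for some $\gamma\in(0,1)$. Thus $\int_\Theta|\widehat\mu(\xi\theta)|^4d\theta\lesssim(1+|\xi|)^{-1-\gamma}$. Multiply by $|\widehat\Phi_{\ell+1}-\widehat\Phi_\ell|^2\lesssim\min(1,L^{-\ell}|\xi|)$ and integrate in $\xi$.
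\end{proof}

\subsection{Averaging over directions}
Let $H(\theta,s)\ge0$ vanish for $|s|>\frac12$. For $0<\Delta\le1$ put
\[
H^*(\theta):=\int\sup_{\theta'\in\Theta,\ |\theta'-\theta|\le\Delta}H(\theta',s)\,ds .
\]
Call a pair $u,v\in\cA^j$ with $u_1\ne v_1$ \emph{long} if $L^j|z_u-z_v|\ge4/\Delta$, and \emph{short} otherwise. We claim that
\begin{equation}\label{eq:transfer}
\sum_{(u,v)\text{ long}}L^{-j}\int_\Theta H(\theta,s_{uv})\,d\theta\lesssim\int_\Theta E_jH^*\,d\theta .
\end{equation}
Indeed, foliate $\Theta$ by meridians with axis $z_u-z_v$. On each meridian the arc $\{|s_{uv}|\le\frac12\}$ has length at most $\Delta$, and $s_{uv}$ parametrizes it with Jacobian comparable to a constant. Hence $\int H(\theta,s_{uv})\,d\theta\lesssim\int\one_{|s_{uv}|\le1/2}H^*\,d\theta$. Now sum, using $\sum_{u_1\ne v_1}L^{-j}\one_{|s_{uv}|\le1/2}\lesssim E_j$.

For $j,\ell\ge1$ define
\[
R_{j,\ell}(\theta):=\sum_{u,v\in\cA^j,\ u_1\ne v_1}L^{-j}\big|(g_{\ell+1}^\theta-g_\ell^\theta)(s_{uv})\big| .
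\]
The absolute values will let us discard arbitrary cylinders in Section \ref{sec:comb}.

\begin{lemma}\label{lem:cross}
There are sets $\mathcal E_\ell\subset\Theta$ with $|\mathcal E_\ell|\lesssim L^{-\gamma\ell}$ such that $\int_{\Theta\setminus\mathcal E_\ell}R_{j,\ell}\lesssim L^{-\gamma\ell}$, uniformly in $j$.
\end{lemma}

\begin{proof}
Bounded $\ell$ are covered by \eqref{eq:short}. By \eqref{eq:scale}, $R_{j,\ell}\le R_{j+1,\ell-1}$. Replacing $\ell$ by $\lfloor\ell/5\rfloor$, we may therefore assume that $j\ge4\ell$.

Let $G^\theta:=g_{\ell+1}^\theta-g_\ell^\theta$ and $\mathcal E_\ell:=\{\|G^\theta\|_1>L^{-\gamma\ell/4}\}$. Lemma \ref{lem:fourier}(b) gives $|\mathcal E_\ell|\lesssim L^{-\gamma\ell/2}$. Apply \eqref{eq:transfer} with $H=|G^\theta(s)|\one_{\theta\notin\mathcal E_\ell}$ and $\Delta=L^{-3\ell}$. As $G^\theta(s)$ is $O(L^{2\ell})$-Lipschitz in $\theta$, we have $H^*\lesssim L^{-\gamma\ell/4}+L^{-\ell}$. The short pairs contribute $O(L^{-c_0\ell})$ by \eqref{eq:short}.
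\end{proof}

To control $E_k$ on $\mathcal E_\ell$ we need a higher moment. The bootstrapping below is in the spirit of work on radial projections such as \cite{OSW}.

\begin{lemma}\label{lem:moment}
Let $\beta(c):=\limsup_{k\to\infty}(ck)^{-1}\log_L\int_\Theta M_k^{1+c}$. Then $\beta(c)\to0$ as $c\downarrow0$.
\end{lemma}

\begin{proof}
We have $0\le\beta\le1$, because $\frac12\le M_k\le L^k$ and $\int M_k\lesssim k+1$. Fix small $\eps,t>0$, and take $\vartheta$ from Lemma \ref{lem:fourier}(a). Write $k=j+\ell$ with $j=(1+t)\ell+O(1)$. Split
\[
E_k=\sum_{u_1\ne v_1}L^{-j}g_\ell^\theta(s_{uv})=E_k^{\rm short}+E_k^{\rm long},
\]
using $\Delta=L^{-\ell}$. If $c$ is small in terms of $t$, then \eqref{eq:short} gives $\int(E_k^{\rm short})^{1+c}\lesssim L^{ck-c_0t\ell}\lesssim1$.

By H\"older's inequality and $E_j\lesssim L^{t\ell}M_\ell$,
\[
(E_k^{\rm long})^{1+c}\lesssim L^{ct\ell}\sum_{\text{long}}L^{-j}H(\theta,s_{uv}),\qquad H:=M_\ell(\theta)^c\,g_\ell^\theta(s)^{1+c}.
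\]
By \eqref{eq:stable}, Jensen's inequality and Lemma \ref{lem:fourier}(a),
\[
H^*\lesssim M_\ell^c\|g_{\ell-1}^\theta\|_2^{2c}\lesssim M_\ell^{(2-\vartheta)c}L^{\eps\vartheta c\ell}.
\]
So \eqref{eq:transfer} yields $\int E_k^{1+c}\lesssim1+L^{(t+\eps\vartheta)c\ell}\int M_j^{1+(2-\vartheta)c}$. Since $M_k=\sum_{i\le k}E_i$, we conclude that
\[
(2+t)\beta(c)\le t+\eps\vartheta+(1+t)(2-\vartheta)\,\beta\big((2-\vartheta)c\big).
\]
Letting $c\downarrow0$ and then $t\downarrow0$ gives $\limsup_{c\downarrow0}\beta(c)\le\eps$.
\end{proof}

\begin{proposition}\label{prop:conv}
The functions $E_k$ converge almost everywhere to a function $E\ge0$, and $\int_\Theta|E_k-E|\lesssim L^{-\gamma k}$.
\end{proposition}

\begin{proof}
Off $\mathcal E_\ell$, use $|E_{\ell+2}-E_{\ell+1}|\le R_{1,\ell}$ and Lemma \ref{lem:cross}. On $\mathcal E_\ell$, bound this difference by $M_{\ell+2}$ and use H\"older's inequality with exponent $1+c$, where $\beta(c)<\gamma/2$. Both integrals decay exponentially in $\ell$.
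\end{proof}

From now on $\gamma\in(0,1)$ is fixed. With $D:=\sum_{k\ge0}|E_k-E|$, we have
\begin{equation}\label{eq:D}
M_k\le D+(k+1)E,\qquad D+E\ge\tfrac12 .
\end{equation}

\section{The Combinatorial Argument}\label{sec:comb}

Any family of cylinders gains energy at the rate $E$ per unit mass and per generation. A family without high stacks has bounded energy, so it must lose mass.

\begin{proposition}\label{prop:comb}
For each $N\ge2$, outside a set of $\theta$ of measure $O(1/N)$,
\[
|\pi_\theta\cS^N|\lesssim\frac{\log N}{N}+\min\Big(1,\frac{D(\theta)}{NE(\theta)}\Big).
\]
\end{proposition}

\begin{proof}
Let $\ell:=\lceil3\gamma^{-1}\log_LN\rceil$. By Lemma \ref{lem:cross} and Proposition \ref{prop:conv}, outside a set of measure $O(1/N)$ we have
\[
\sum_{j\le N}R_{j,\ell}\le\frac1N,\qquad|E_{\ell+1}-E|\le\frac1{8N}.
\]
Fix such a $\theta$. If $E<1/(4N)$, then $D\ge\frac14$ and the claim is trivial. So we may assume that $E_{\ell+1}\ge E/2>0$.

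Let $H\ge1$. Two words $u,v$ of the same length, possibly equal, are \emph{neighbours} if $|s_{uv}|\le\frac12$. A word is \emph{crowded} if it has more than $H$ neighbours. Let $\cG_k$ consist of the words of length $k$ with no crowded prefix, the word itself included. Put $p_k:=L^{-k}\#\cG_k$, which is nonincreasing. For $\mathcal W\subset\cA^k$ define
\[
M(\mathcal W,i):=\sum_{u,v\in\mathcal W}L^{-k}g_i^\theta(s_{uv}).
\]
Only neighbours contribute, so $M(\cG_k,\ell)\le HM_\ell$.

Let $k<N$, and let $\mathcal C$ be the set of children of $\cG_k$. Using \eqref{eq:scale} and separating the diagonal,
\[
M(\mathcal C,\ell)=M(\cG_k,\ell+1)\ge M(\cG_k,\ell)+p_kE_{\ell+1}-\sum_{j\le k}R_{j,\ell}.
\]
Here $R_{j,\ell}$ bounds the contribution of the pairs whose common prefix has length $k-j$. Parents of neighbours are neighbours, so each word of $\mathcal C$ has at most $LH$ neighbours. Deleting the crowded words from $\mathcal C$ therefore gives
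\[
M(\cG_{k+1},\ell)\ge M(\cG_k,\ell)+\tfrac12p_kE-N^{-1}-2LHM_\ell\,(p_k-p_{k+1}).
\]
Summing over $k<m$, we obtain
\begin{equation}\label{eq:survive}
p_m\le\frac{C_0HM_\ell}{mE}\qquad(1\le m\le N).
\end{equation}

If $u$ is crowded, the maximal function of $\nu_\theta$ is at least $H/2$ on $\pi_\theta S_uB$. By the weak $(1,1)$ inequality, the union of all these intervals has length $O(1/H)$. Write $a_m:=|\pi_\theta\cS^m|$. Self-similarity inside the cylinders of $\cG_m$ gives $a_{2m}\le C/H+p_ma_m$. With $H=mE/(4C_0M_\ell)$, this and \eqref{eq:survive} give
\[
a_{2m}\le\frac{CM_\ell}{mE}+\frac{a_m}4 .
\]
(If this $H$ is less than $1$, the inequality is trivial.) Iterating along powers of two, and using monotonicity, gives $Na_N\lesssim1+M_\ell/E$. Now apply \eqref{eq:D}.
\end{proof}

It remains to prove the following estimate.

\begin{theorem}\label{thm:small}
For $0<\delta<1$, the set $\{\theta\in\Theta:E\le\delta D\}$ has measure $O(\delta)$.
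\end{theorem}

\section{Small Values and Approximate Tilings}\label{sec:tiling}

\subsection{A reduction, and a guide to the parameters}
Put $A:=21+2/c_0$ and $\eps:=\gamma/(2A)$. For almost every $\theta$, the sequence $L^{\eps i}|E_i-E|$ tends to zero. Let $k$ be the first index at which it is maximal. On $\{E\le\delta D\}$ we have $D\ge\frac14$, so there is a power of two $Q$ with $Q\le|E_k-E|<2Q$. This divides $\{E\le\delta D\}$ into classes $\cB=\cB(k,Q)$. Set
\[
\Lambda:=C_*L^{\eps k},\qquad\eta:=\delta\Lambda Q,
\]
where $C_*$ is a large constant. Until the final summation, implicit constants do not depend on $C_*$. They can therefore be absorbed by any fixed positive power of $\Lambda$.

On $\cB$ we have $|E_i-E|\le2QL^{\eps(k-i)}$ for all $i$. Hence $D\le\Lambda Q/4$, and so $Q\ge\Lambda^{-1}$ and $E\le\eta$. If $\delta\le\Lambda^{-2}$, then $\eta\le Q/\Lambda$, and therefore
\begin{equation}\label{eq:class}
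\Lambda^{-1}\le Q\le E_k\le L^k,\qquad E_i\le\eta+2QL^{\eps(k-i)}\le\eta+2L^{2k-\eps i}.
\end{equation}

\begin{proposition}\label{prop:rigid}
Suppose that $\delta\le\Lambda^{-2}$ and $\eta\le\Lambda^{-20}$. Then $\cB$ occupies a proportion $\lesssim\Lambda^{10+2/c_0}\eta$ of any cube of side $L^{-k}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:small}, assuming Proposition \ref{prop:rigid}]
By Proposition \ref{prop:conv}, we always have $|\cB|\lesssim L^{-\gamma k}/Q$. If $\delta>\Lambda^{-2}$, summing over $Q\ge\Lambda^{-1}$ gives $O(\delta\Lambda^3L^{-\gamma k})$.

Let $\delta\le\Lambda^{-2}$. By \eqref{eq:class}, only $O(\log\Lambda)$ values of $Q$ occur. We claim that $|\cB|\lesssim\delta\Lambda^AL^{-\gamma k}$ for each of them. If $\eta>\Lambda^{-20}$, this follows from $1/Q<\delta\Lambda^{21}$.

Otherwise, by Proposition \ref{prop:rigid}, it suffices to cover $\cB$ by cubes of side $L^{-k}$ and total volume $O(L^{-\gamma k}/Q)$. For $k=0$ this is trivial, as $Q\le1$. For $k\ge1$, let $\theta'\in\Theta$ lie within $L^{-k-i_0}$ of $\cB$. By \eqref{eq:stable} and \eqref{eq:class},
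\[
E_{k-1}(\theta')\gtrsim Q,\qquad E_{k+i_0+1}(\theta')\lesssim Q(\Lambda^{-1}+L^{-\eps i_0}).
\]
For a large constant $i_0$, these two values differ by $\gtrsim Q$. By Proposition \ref{prop:conv}, such $\theta'$ form a set of measure $O(L^{-\gamma k}/Q)$. This gives the required cover.

Finally, $\sum_k\Lambda^A(\log\Lambda)L^{-\gamma k}<\infty$ by the choice of $\eps$.
\end{proof}

In the rest of this section and in the next, we assume the hypotheses of Proposition \ref{prop:rigid}. Define
\[
T:=(\Lambda^{10}L^{2k})^{1/\eps},\qquad n:=\big\lceil\eps^{-1}\log_L(T^{100}/\eta)\big\rceil,\qquad\kappa:=n\eta,\qquad\tau:=L^{-10n}.
\]
Then $\log T\approx\log\Lambda$, $n\approx\log(1/\eta)$ and $\kappa\le\Lambda^{-10}$. These parameters are common to the whole class.

Fix $\theta\in\cB$, write $\pi=\pi_\theta$ and $\nu=\nu_\theta$, and put $K:=M_n(\theta)$. By \eqref{eq:D} and \eqref{eq:class},
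\begin{equation}\label{eq:K}
\tfrac12\le K\le2\Lambda Q\le T,\qquad KL^{-n}\le\eta,\qquad E_i\le2\eta\quad(i\ge n).
\end{equation}
We also have, for $r\ge\tau$ and $t\ge2L^2$,
\begin{equation}\label{eq:far}
(\mu\times\mu)\big\{|\pi(x-x')|\le r,\ |x-x'|\ge tr\big\}\lesssim r\big(\kappa+L^{2k}t^{-\eps}\big).
\end{equation}
To see this, choose $j$ with $2r\le L^{-j}<2Lr$. The common prefix of such a pair has a length $i$ with $L^{j-i}\ge t/(2L)$. By \eqref{eq:incr}, the left side is $\lesssim r\sum_iE_{j-i}$, summed over these $i$. Now use \eqref{eq:class}.

\subsection{The projected measure is nearly flat}
If $\pi\cS$ has positive length, it satisfies the open set condition \cite{Schief}, and $\nu$ is normalized Lebesgue measure on it. The next lemma is an approximate version of this fact.

Let $\varphi:=\phi_{L^{-11n}}*\phi_{L^{-13n}}$. For $w\in\cA^{10n}$ put $f_w:=(\pi_\#\mu_w)*\varphi$. This function has integral $\tau$ and is supported within $\tau$ of $\pi z_w$. Define
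\[
f:=\sum_wf_w=\nu*\varphi,\qquad f^*:=\max_wf_w,\qquad e:=|f-K|+(f-f^*).
\]
Note that $|f^*-K|\le e$.

\begin{lemma}\label{lem:flat}
\begin{enumerate}[(a)]
\item $\int f(f-K)_+\lesssim\kappa$.
\item $\int(\nu*\Phi_j-2K)_+\,d\nu\lesssim\kappa$ for $n\le j\le4n$.
\item $\int\big(\int_{|u-\pi x|\le r}e(u)\,du\big)\,d\mu(x)\lesssim\kappa r$ for $L^{-4n}\le r\le L^{-2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Decompose $F:=\nu*\phi_{L^{-13n}}=\sum_vF_v$ over the words $v\in\cA^{12n}$. By \eqref{eq:scale}, $\int F_v^2=K\int F_v$. So $F_v^2-KF_v$ has mean zero, and it is supported in an interval of length $L^{-12n}$. Convolution with $\phi_{L^{-11n}}$ thus reduces its $L^1$ norm by a factor $O(L^{-n})$. Also
\[
\int\Big(F^2-\sum_vF_v^2\Big)=M_{13n}-M_n\lesssim\kappa .
\]
By Cauchy--Schwarz, $f^2-Kf\le(F^2-KF)*\phi_{L^{-11n}}$. The right side has $L^1$ norm $\lesssim\kappa+KL^{-n}\lesssim\kappa$.

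(b) Let $\bar f:=f*\Phi_j$. The kernel $\Phi_j$ is $L^{8n}$-Lipschitz. So replacing $\nu*\Phi_j$ by $\bar f$, and $d\nu$ by $f\,du$, costs $O(\eta)$. By (a) and Jensen's inequality,
\begin{equation}\label{eq:jensen}
\int(\bar f-K)_+^2\le\int(f-K)_+^2\lesssim\kappa .
\end{equation}
Now use $f(\bar f-2K)_+\le(\bar f-K)_+^2+(f-K)_+(\bar f-K)_+$.

(c) Since $\varphi*\varphi\lesssim\Phi_{11n-1}$, \eqref{eq:incr} and \eqref{eq:K} give
\[
\int f(f-f^*)\le\sum_{w\ne w'}\int f_wf_{w'}\lesssim\kappa .
\]
Put $e_1:=(f-K)_++(f-f^*)\one_{f\ge K/2}$. With (a), we obtain $K\int e_1+\int e_1^2\lesssim\kappa$. Hence $\int\bar fe_1\lesssim\kappa$, by \eqref{eq:jensen}.

As in (b), $\int\bar ff\ge M_j-O(\eta)\ge K-O(\eta)$. That is, $\int\bar f(K-f)\lesssim\eta$. Since $e\le2(K-f)+4e_1$, it follows that $\int\bar fe\lesssim\kappa$. Take $j$ with $3r\le L^{-j}<3Lr$, so that $\bar f(u)\gtrsim r^{-1}\nu[u-r,u+r]$.
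\end{proof}

We now lift the line back to $\cS$ by a Borel map $X:\R\to\cS$. If $f(u)>0$, choose $w(u)$ with $f_{w(u)}(u)=f^*(u)$ and put $X(u):=z_{w(u)}$. In this case $|\pi X(u)-u|\le\tau$. If $f(u)=0$, let $X(u)$ be a point of $\cS$ whose projection is nearest to $u$.

\subsection{Systems of windows}

\begin{lemma}\label{lem:windows}
Let $3n\le j\le4n$. There are a length $r\in[L^{-j},T^8L^{-j}]$, a power of two $\rho$ with
\[
\max(1,\Lambda^{-2/c_0}L^k)\lesssim\rho\le T,
\]
and disjoint intervals $J$ of length $r$, with union $\Omega$, such that:
\begin{enumerate}[(i)]
\item $\Lambda^{-2}\le K|\Omega|\le2$;
\item $\int_Je\le\Lambda^2\kappa r$ for each $J$;
\item $\diam X(\frac32J)\lesssim\rho r$, where $\frac32J$ is the concentric dilate;
\item two points of $\cS$ at distance $\gtrsim\rho r$ project into the middle third of $J$.
\end{enumerate}
\end{lemma}

We call such a family a \emph{system of windows of height $\rho$}.

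\begin{proof}
For $x\in\cS$ let $\rho(x,s):=s^{-1}\diam\{x'\in\cS:|\pi(x'-x)|\le s\}$. For $s\le1$ this is $\gtrsim1$.

We claim that $\rho(x,L^{-j})\gtrsim\Lambda^{-2/c_0}L^k$ on a set of $\mu$-measure $\gtrsim\Lambda^{-1}$. This is trivial if $k=0$. Otherwise, let $G$ be the set of $x$ for which some $x'$ satisfies $|\pi(x-x')|\le L^{-j}$ and has a common prefix with $x$ of length exactly $j-k$. By \eqref{eq:incr} and Lemma \ref{lem:flat}(b),
\[
Q\le E_k\le\int_G\nu*\Phi_j(\pi x)\,d\mu(x)\le2K\mu(G)+C\kappa .
\]
Thus $\mu(G)\gtrsim\Lambda^{-1}$. By Lemma \ref{lem:geom}(b), outside a set of $x$ of measure $O(\Lambda^{-2})$, every such $x'$ satisfies $|x-x'|\ge\Lambda^{-2/c_0}L^{k-j}$. This proves the claim.

Consider the scales $r_i:=100^iL^{-j}$ for $0\le i\le\log_2T+C$. If $\rho(x,r_i)>T$, then by Lemma \ref{lem:geom}(a) a set of $x'$ of measure $\gtrsim r_i$ satisfies $|\pi(x-x')|\le3r_i$ and $|x-x'|\ge Tr_i/3$. By \eqref{eq:far}, such $x$ have measure $O(\Lambda^{-10})$. Together with Lemma \ref{lem:flat}(c), this shows that a set of $x$ of measure $\gtrsim\Lambda^{-1}$ satisfies the claim and also, for all these $i$,
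\[
\rho(x,r_i)\le T,\qquad\int_{|u-\pi x|\le10r_i}e\le\Lambda^2\kappa r_i .
\]
For such $x$, take the first $i$ with $\rho(x,r_{i+1})\le2\rho(x,r_i)$. It exists, and $\rho(x,r_i)\ge\rho(x,r_0)$. By pigeonholing, we may fix $i$ and the dyadic size $\rho$ of $\rho(x,r_i)$ on a set of measure $\gtrsim\Lambda^{-1}(\log T)^{-2}$.

Put $r:=6r_i$, and choose a maximal disjoint family of intervals of length $r$ centred at projections of points of this set. Properties (ii)--(iv) follow from the construction. The doubled intervals cover the projection of the set, and each has $\nu$-measure $\lesssim Kr$. This gives the lower bound in (i). The upper bound holds because $\int_Jf\ge Kr/2$.
\end{proof}

Given a system of windows and a \emph{lag} $\sigma\in(0,1]$, define
\[
\omega(\sigma):=\frac{K}{\rho r|\Omega|}\sum_J\int_{u,\,u+\sigma r\in J}|X(u+\sigma r)-X(u)|\,du,\qquad
\bar\omega(\sigma):=\frac1\sigma\int_0^\sigma\omega .
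\]
We call $X(u+\sigma r)-X(u)$ the \emph{jump} at $u$. It is \emph{steep} if its length is at least $C_1\rho\sigma r$, where the constant $C_1$ will be fixed in Lemma \ref{lem:compress}. Let $\omega^\sharp(\sigma)$ be the contribution of the steep jumps to $\omega(\sigma)$. Then
\begin{equation}\label{eq:steep}
\omega(\sigma)\le\omega^\sharp(\sigma)+C_1K\sigma .
\end{equation}

\begin{lemma}\label{lem:modulus}
Every system of windows has the following properties.
\begin{enumerate}[(a)]
\item If $L^{-2n}\le\sigma\le T^{-2}$, then $\bar\omega(\sigma)\lesssim\Lambda^2(\kappa+L^{2k}\sigma^{\eps/2})\lesssim\Lambda^{-8}$.
\item Define $\alpha\approx1$ by $T^{2\alpha}=\Lambda$. There is $\sigma_1\in[T^{-2},1]$ such that $\omega_1:=\omega^\sharp(\sigma_1)\gtrsim\Lambda^{-1}$ and
\[
\bar\omega(\sigma)\lesssim(\sigma/\sigma_1)^\alpha\omega_1+\Lambda^{-8}\qquad(L^{-2n}\le\sigma\le\sigma_1).
\]
\end{enumerate}
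\end{lemma}

\begin{proof}
(a) The quantity $\bar\omega(\sigma)$ is an integral over pairs $u,u'$ in a common window with $|u-u'|\le\sigma r$. By (ii) and (iii), the pairs with $f^*<K/2$ at either point contribute $O(\Lambda^2\kappa)$. The pairs with $|X(u)-X(u')|\le\sigma^{1/2}r$ contribute $O(K\sigma^{1/2})$, and $K\le2\Lambda L^k$.

For each remaining pair, $\cS_{w(u)}\times\cS_{w(u')}$ lies in the set in \eqref{eq:far}, with radius $2\sigma r$ and $t=\sigma^{-1/2}/4$. Since $f_{w(u)}(u)f_{w(u')}(u')\ge K^2/4$, these pairs have measure $\lesssim K^{-2}\sigma r(\kappa+L^{2k}\sigma^{\eps/2})$. Now use (i) and (iii).

(b) Fix a window $J$. Lemma \ref{lem:geom}(c) splits $\cS$ into two sets $P_1,P_2$ at distance $\gtrsim\rho r$, each containing one of the points in (iv). By Lemma \ref{lem:geom}(a), for $m=1,2$,
\[
r\lesssim\int_J\sum_{z_w\in P_m}f_w\le K\,|J\cap X^{-1}P_m|+2\int_Je .
\]
So both sets $J\cap X^{-1}P_m$ have measure at least $\sigma_0r$, where $\sigma_0:=c/K$. We take $c$ so small that jumps between $P_1$ and $P_2$ are steep at all lags up to $\sigma_0$.

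The pairs $u,u'\in J$ with $|u-u'|\le\sigma_0r$ that lie in different sets have measure $\gtrsim(\sigma_0r)^2$. This is clear if some subinterval of length $\sigma_0r$ is divided equally. If none is, then by continuity the same set is the minority in every such subinterval, and each of its points has partners of measure at least $\sigma_0r/2$.

It follows that the mean of $\omega^\sharp$ over $[0,\sigma_0]$ is $\gtrsim K\sigma_0\approx1$. By (a), $\omega^\sharp\gtrsim1$ somewhere in $[T^{-2},\sigma_0]$. Choose $\sigma_1$ in this interval to maximize $\sigma^{-\alpha}\omega^\sharp(\sigma)$ up to a factor of two. Then $\omega_1\gtrsim(\sigma_1/\sigma_0)^\alpha\ge\Lambda^{-1}$. By \eqref{eq:steep} and $\alpha\le1$, we get $\omega(\sigma)\lesssim(\sigma/\sigma_1)^\alpha\omega_1$ for $T^{-2}\le\sigma\le\sigma_1$. Part (a) handles the smaller lags.
\end{proof}

\section{Rigidity of Approximate Tilings}\label{sec:rigid}

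\subsection{Compression}
Let $\theta'\in\cB$ be a second direction, and mark its associated objects with primes. When $\theta$ changes to $\theta'$, the mass lying over $u$ moves by $(\theta'-\theta)\cdot X(u)$. A jump against this motion squeezes the tiling. The next lemma says that Lemma \ref{lem:flat}(a) leaves little room for this.

\begin{lemma}\label{lem:compress}
There are constants $C_1,C_2$ with the following property. Let $\theta,\theta'\in\cB$ both have a system of windows of height $\rho$. Suppose that $h:=|\theta'-\theta|$ satisfies $L^{-2n}\le h\rho\le\Lambda^{-1}$.

Take at most $n$ systems of height $\rho$ for $\theta$. For each, take a lag $\sigma\in[L^{-2n},1]$ and a measurable set $Z$ of points at which the jump is steep. Write $\omega(Z)$ for the contribution of $Z$ to $\omega(\sigma)$. Assume that:
\begin{enumerate}[(1)]
\item every jump $\xi$ on $Z$ satisfies $(\theta'-\theta)\cdot\xi\le-h|\xi|/4$;
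\item $\omega(Z)\ge C_2\,\bar\omega(C_2h\rho)$;
\item the sets $Z+[0,\sigma r]$ belonging to different systems are disjoint.
\end{enumerate}
Then, summing over the systems,
\[
\sum\frac{h\rho}{\sigma}\,\omega(Z)\lesssim\Lambda^4\kappa .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an upper bound in the direction $\theta'$.} Let $V_i\subset\R$ be disjoint, and let $\psi_i:\R\to[0,1]$ be $L^{7n}$-Lipschitz. We claim that
\begin{equation}\label{eq:room}
\sum_i\int_{V_i}\psi_i(\theta'\cdot X(u))f^*(u)\,du\le K'\sum_i\int\psi_i+\frac{C\kappa}{K'} .
\end{equation}
Put $c_{iw}:=\tau^{-1}\int_{V_i\cap\{w(u)=w\}}f_w$ and $F_i:=\sum_wc_{iw}f'_w$. Then $\sum_ic_{iw}\le1$, so $\sum_iF_i\le f'$. The left side of \eqref{eq:room} differs from $\sum_i\int\psi_iF_i$ by at most $L^{7n}\tau\le\kappa/K'$. Finally, Lemma \ref{lem:flat}(a) gives
\[
\sum_i\int(F_i-K')_+\le\int(f'-K')_+\lesssim\kappa/K' ,
\]
and \eqref{eq:room} follows.

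\emph{Step 2: comparison of $K$ and $K'$.} Let $Y(u):=(\theta'-\theta)\cdot X(u)$. Where $f>0$, we have $|\theta'\cdot X(u)-u-Y(u)|\le\tau$. On a window $J$, the oscillation of $Y$ is $O(h\rho r)$. So there is an admissible $\psi_J$ that equals $1$ on $\theta'\cdot X(J\cap\{f>0\})$ and has $\int\psi_J\le r(1+Ch\rho)$. Apply \eqref{eq:room} to the windows of one system. By (i) and (ii),
\[
K\le K'(1+Ch\rho)+C\Lambda^2\kappa(1+K/K').
\]
This implies $K\le2K'$. The same holds with $\theta$ and $\theta'$ interchanged. Hence
\begin{equation}\label{eq:KK}
K'\approx K,\qquad|K'-K|\lesssim Kh\rho+\Lambda^2\kappa .
\end{equation}

\emph{Step 3: test functions.} Fix a window $J$ in one of the systems. Put $s:=\sigma r$ and $Z_J:=Z\cap J$. Extend $Y|_J$ by reflection at the endpoints, and let $b$ be its convolution with $\phi_{C_2h\rho r}$. If $C_2$ is large, then $|b'|\le\frac12$. Summing over the windows of the system,
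\begin{equation}\label{eq:Yb}
K\int_\Omega|Y-b|\lesssim h\rho r|\Omega|\,\bar\omega(C_2h\rho),
\end{equation}
with an absolute implicit constant.

Let $\chi(u):=s^{-1}|Z_J\cap[u-s,u]|$. This function is $s^{-1}$-Lipschitz, and $V:=\{\chi>0\}\subset Z_J+[0,s]\subset J$. Define $\psi$ by $\psi(u+b(u))=\chi(u)$ for $u\in J$, and $\psi=0$ elsewhere. Then $\psi$ is $2s^{-1}$-Lipschitz, and
\[
\int\psi=\int\chi\,(1+b')=|Z_J|+\frac1s\int_{Z_J}\big(b(u+s)-b(u)\big)\,du .
\]
By hypothesis (1),
\[
\int\psi\le|Z_J|-\frac h{4s}\int_{Z_J}|X(u+s)-X(u)|\,du+\frac2s\int_J|Y-b| .
\]
On the other hand, replacing $f^*$ by $\min(f^*,K)\ge K-e$ gives
\[
\int_V\psi(\theta'\cdot X)f^*\ge K|Z_J|-\int_Ve-\frac{2K}s\int_J\big(|Y-b|+\tau\big).
\]

\emph{Step 4: summation.} By (3), the sets $V$ are disjoint over all windows of all systems. Insert the last two displays into \eqref{eq:room}. Then use \eqref{eq:KK} and \eqref{eq:Yb}. We obtain
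\[
\sum\Big[\frac{h\rho|\Omega|}\sigma\big(c\,\omega(Z)-C\bar\omega(C_2h\rho)\big)-CKh\rho|Z|\Big]
\lesssim\int_We+\Lambda^2\kappa|W|+\frac\kappa K,
\]
where $W$ is the union of all the windows. The terms containing $\tau$ total $O(nL^{-4n})$ and have been absorbed into $\kappa/K$.

The set $W$ is covered by a subfamily of windows with overlap at most two. Each has $\int_Jf\ge K|J|/2$, so their total length is at most $4/K$. By (ii), the right side is therefore $O(\Lambda^2\kappa/K)$.

Steepness gives $K|Z|\le|\Omega|\,\omega(Z)/(C_1\sigma)$. So if $C_1$ and $C_2$ are large, both negative terms are absorbed by the main term. Multiply by $K$ and use $K|\Omega|\ge\Lambda^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
We apply Lemma \ref{lem:compress} twice. A single system proves the proposition with $\kappa=n\eta$ in place of $\eta$. Using many systems at once then removes the factor $n$.

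Fix a finite $\frac14$-net in $\mathbb S^{d-1}$. Say that a jump $\xi$ \emph{points along} a net vector $\mathbf v$ if $|\xi/|\xi|-\mathbf v|\le\frac14$.

\smallskip
\emph{Coarse jumps.} Given a system, take $\sigma_1$ and $\omega_1$ from Lemma \ref{lem:modulus}. There are a net vector $\mathbf v_1$ and a set $Z_1$ of steep jumps at lag $\sigma_1$, all pointing along $\mathbf v_1$, with $\omega(Z_1)\gtrsim\omega_1$. Put
\[
h_0:=\frac{2^{\lfloor\log_2\sigma_1\rfloor}}{\Lambda\rho}\lesssim\Lambda^{2/c_0}L^{-k}.
\]

\emph{Fine jumps.} These are needed only when $n>\Lambda^2$. In that case $T^{100}n\le\eta^{-\eps/100}$, if $C_*$ is large. Let $p:=\lceil\eta^{-\eps/8}\rceil$.

Partition $\cS$ by Lemma \ref{lem:geom}(c) at the scale $r/T^2$. Let $X_*(u)$ be a fixed representative of the cell containing $X(u)$, and define $\omega_*$ as $\omega$ with $X_*$ in place of $X$. Then $\omega_*(\sigma_1)\ge\omega_1-CK/T^2\ge\omega_1/2$. By the triangle inequality, $\omega_*(\sigma_1/p)\ge\omega_1/(2p)$.

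Wherever $X_*$ has a nonzero jump, the jump of $X$ has comparable length. This length is at least $c_1r/T^2$, so the jump is steep at lag $\sigma_1/p$. Thus there are a net vector $\mathbf v_2$ and a set $Z_2$ of such jumps, all pointing along $\mathbf v_2$, with
\begin{equation}\label{eq:fine}
\omega(Z_2)\gtrsim(\Lambda p)^{-1}.
\end{equation}

Carry out this construction for each $j$ in a progression of step $\lceil20\log_LT\rceil$ in $[3n,3n+\frac12\log_Lp]$. This gives $\gtrsim n/\log T$ systems, and at most $n$.

The sets $Z_2+[0,\sigma_1r/p]$ of these systems are disjoint. Indeed, let $r$ and $\tilde r$ be the window lengths of an earlier and a later system. Then $4r/p\le\tilde r\le T^{-12}r$. Suppose that $u$ lies in the earlier $Z_2$ and that $[u,u+\sigma_1r/p]$ meets a later window $\tilde J$. Then this interval lies in $\frac32\tilde J$. By (iii), the jump at $u$ has length $\lesssim T\tilde r\le T^{-11}r$, a contradiction.

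\smallskip
\emph{Labels.} Give each system the label $(\rho,h_0,\mathbf v_1,\mathbf v_2)$. There are $O(\log^2T)\le\Lambda$ possible labels. If $n>\Lambda^2$, assign to $\theta$ a label shared by at least $n/\Lambda$ of its systems. If $n\le\Lambda^2$, use the single system with $j=3n$ and set $\mathbf v_2:=\mathbf v_1$.

Suppose that $\theta$ and $\theta'$ have the same label, and that $h=|\theta'-\theta|$ satisfies
\begin{equation}\label{eq:cone}
h\le h_0,\qquad|(\theta'-\theta)\cdot\mathbf v_m|\ge h/2\quad(m=1,2).
\end{equation}
We claim that
\begin{equation}\label{eq:close}
h\le\Lambda^9\eta h_0 .
\end{equation}
We may assume that $h\ge\eta h_0$, so that $L^{-2n}\le h\rho\le\sigma_1/\Lambda$.

After interchanging $\theta$ and $\theta'$ if necessary, hypothesis (1) of Lemma \ref{lem:compress} holds for the set $Z_1$ of one system. Hypothesis (2) holds by Lemma \ref{lem:modulus}(b), which gives $\bar\omega(C_2h\rho)\lesssim\Lambda^{-\alpha}\omega_1+\Lambda^{-8}$. Since $h\rho/\sigma_1\approx h/(\Lambda h_0)$ and $\omega_1\gtrsim\Lambda^{-1}$, the lemma yields
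\[
h\lesssim\Lambda^6\kappa h_0 .
\]
If $n\le\Lambda^2$, this proves \eqref{eq:close}.

If $n>\Lambda^2$, it shows that $C_2h\rho\le\eta^{1/2}$. Lemma \ref{lem:modulus}(a) then gives $\bar\omega(C_2h\rho)\lesssim T\eta^{\eps/4}$ for every system, which is much smaller than \eqref{eq:fine}. Interchange $\theta$ and $\theta'$ again if necessary. Lemma \ref{lem:compress} now applies to the sets $Z_2$ of all systems with the given label, and yields
\[
\frac n\Lambda\cdot\frac{hp}{\Lambda h_0}\cdot\frac1{\Lambda p}\lesssim\Lambda^4n\eta .
\]
This proves \eqref{eq:close}.

\smallskip
\emph{Conclusion.} Fix a label, and choose a unit vector $\mathbf v$ with $|\mathbf v\cdot\mathbf v_m|\ge1/\sqrt2$ for $m=1,2$. Let $F$ be the closure of the set of directions with this label. Since \eqref{eq:cone} implies \eqref{eq:close}, two points of $F$ on a line parallel to $\mathbf v$ are at distance at most $\Lambda^9\eta h_0$ or at least $h_0$. By Fubini's theorem, $F$ occupies a proportion
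\[
\lesssim\Lambda^9\eta\,(1+h_0L^k)\lesssim\Lambda^{9+2/c_0}\eta
\]
of any cube of side $L^{-k}$. Summing over the labels proves Proposition \ref{prop:rigid}, and with it Theorem \ref{thm:small}. \qed

\section{Completion of the Proof and Principal Examples}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:small},
\[
\int_\Theta\min\Big(1,\frac D{NE}\Big)\,d\theta
\lesssim\frac1N+\int_{1/N}^1\Big|\Big\{E\le\frac D{Nt}\Big\}\Big|\,dt
\lesssim\frac{\log N}N .
\]
Now integrate Proposition \ref{prop:comb}, using $|\pi_\theta\cS^N|\le1$ on its exceptional set.
\end{proof}

\subsection{Rational product Cantor sets}
Let $\cA=A_1\times\dots\times A_d$, where $A_i\subset\{0,\dots,L-1\}$ and $\prod_i\#A_i=L$. Suppose that at least two of the $A_i$ have more than one element. The open unit cube verifies the open set condition, and $\cA$ is not collinear. So Theorem \ref{thm:main} applies. In particular, the bound $N^{-1}\log N$ holds for every set in the main theorem of \cite{Mar}, including the $2^d$-corner Cantor sets, and the three alternative hypotheses of that theorem can be dropped.

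\subsection{The four-corner set and the gasket}
The choice $\cA=\{0,3\}^2$ gives the upper bound in Theorem \ref{thm:corner}. By \cite[Theorem 1]{BV}, the $N$th generation of $\mathcal K$ has Favard length at least $cN^{-1}\log N$. This completes the proof of Theorem \ref{thm:corner}, and shows that the rate in Theorem \ref{thm:main} cannot be improved in general.

Section 3 of \cite{BV} gives the same lower bound for the one-dimensional Sierpi\'nski gasket. Its Favard length therefore also decays at the exact order $N^{-1}\log N$.

\section*{Future Directions}
Together with Mattila's lower bound, Theorem \ref{thm:main} determines the Favard decay of each of its sets to within a factor $\log N$. We have not determined which sets need this factor. It is natural to expect the order $N^{-1}$ whenever $D/E$ is integrable. Proving this would require removing the term $N^{-1}\log N$ from Proposition \ref{prop:comb}. Our argument also does not treat rotations or unequal contraction ratios.

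\end{document}
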